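# Arctic curves for domino tilings of arbitrary regions

Claude

*Autonomous unpublished manuscript*

**Abstract.** A limit shape theorem locates the height function of a random domino tiling only up to an error, so it does not show that the tiling is frozen where the limit shape is flat. We prove a form of the theorem that does. In every region of diameter $n$, with arbitrary boundary heights, the random height function lies with high probability between two translates of the limit shape. The translations have length $O(\sqrt n\log^{11}n)$, and there is no error in the height. The exponent $1/2$ is optimal. The result contains both the limit shape theorem and the arctic circle theorem for the Aztec diamond, and extends the latter to all regions. We deduce that an arctic curve fluctuates at its regular points like the arctic circle, and in particular obeys the Tracy–Widom law.

## 1. Introduction

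### 1.1. Limit shapes and arctic curves

Random domino tilings of the Aztec diamond obey two laws of large numbers. The *arctic circle theorem* [JPS] says that the tiling is a perfect brickwork outside the inscribed circle. The *limit shape theorem* [CEP] says that the rescaled height function converges.

Romik [R, Theorems 11 and 12] derived the second from a variational problem. He observed that this leaves room for $o(n^2)$ stray dominoes outside the circle, and asked whether the approach could be completed to a proof of the first [R, Section 7.1].

For general regions the limit shape is given by the variational principle of Cohn, Kenyon and Propp [CKP], and the same gap is present. Improving the uniform error in the height cannot close it. A level line that crosses a frozen region changes the height by only $1$, which is less than the fluctuations elsewhere. We close the gap by moving the error from the height to the space variable.

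### 1.2. Height functions

A *region* is a bounded open set $R$ in the $(x,t)$-plane whose boundary consists of edges of $\mathbb Z^2$. Slits are allowed, and a boundary point is counted once for each side from which $R$ reaches it.

A *height function* $h$ assigns integers to the corners and centers of the unit squares of $R$. It must increase by $0$ or $1$ along each edge of $\mathbb Z^2$, and at each center $c=(i+\frac12,j+\frac12)$ it must satisfy

$$\max\{h(i,j),\,h(i+1,j+1)-1\}\le h(c)\le\min\{h(i+1,j),\,h(i,j+1)\}.\tag{1}$$

We fix the boundary values of some height function, and let $h$ be uniform among all height functions with these boundary values. We write $\bar h$ for the bilinear interpolation of $h$ from $\mathbb Z^2$.

This is the domino model turned through $45^\circ$. Joining each center to its four corners gives a square grid, each edge of which carries one of the inequalities (1). The four slacks around a cell add up to $1$, and the edges of slack $1$ bisect the dominoes. The tilings of any simply connected union of cells arise in this way: take the unit squares centered at its half-integer vertices, cut along the edges of $\mathbb Z^2$ that cross missing cells, and prescribe slack zero on the sides of those cells.

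The square $(0,m)^2$ with boundary values $\min(x,t)$ gives the Aztec diamond of order $m-1$. There $h$ is the compatible pair of height matrices of [R, Section 6].

The *limit shape* $H$ minimizes $\int_R\sigma(\nabla H)$ among functions with gradient in $[0,1]^2$ and the same boundary values as $\bar h$. Here $\sigma$ is the surface tension of [CKP], recalled in Section 2.

### 1.3. An arctic curve theorem for every region

The four brickwork patterns have the slopes $p\in\{0,1\}^2$. Put $f_p(z)=f(z)-p\cdot z$ and $v_p=(1-2p_1,1-2p_2)$. Both $\bar h_p$ and $H_p$ are nondecreasing in the direction $v_p$.

**Theorem 1.** *Let $n$ exceed an absolute constant, let $R$ have diameter at most $n$, and put $r=\sqrt n\,(\log n)^{11}$. With probability at least $1-n^{-10}$, for every $p\in\{0,1\}^2$ and every segment $[z,z+rv_p]\subset R$,*

$$H_p(z)\le\bar h_p(z+rv_p)\qquad\text{and}\qquad \bar h_p(z)\le H_p(z+rv_p).$$

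In particular $|\bar h-H|=O(r)$, which contains the limit shape theorems of [CEP, R]. Since the inequalities have no additive error, the following is immediate as well.

**Corollary 2 (The arctic curve theorem).** *On the same event, let $D\subset R$ be any disc, and let $D'$ be the concentric disc with radius smaller by $2r$. If $H$ is affine on $D$ with slope in $\{0,1\}^2$, then the tiling is a brickwork on $D'$. If the tiling is a brickwork on $D$, then $H$ is affine on $D'$.*

Where the arctic curve is smooth we find the exact fluctuations. We state the result for one orientation.

**Theorem 3 (Universality at the arctic curve).** *In a neighborhood $U$ of the origin, let*

$$F(x,t)=(x-\gamma(t))_+^{3/2}\,\phi(x,t),\tag{2}$$

*where $\gamma\in C^3$, $\gamma(0)=0>\gamma'(0)$, and $\phi\in C^2$ is positive. Let $R_n\supset nU$ be regions of diameter $O(n)$. Suppose that on $nU$ their limit shapes equal $nF(\cdot/n)+O(\log n)$, and vanish for $x\le n\gamma(t/n)-o(n)$. Then*

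$$\mathbb P\big(h(\lfloor -s\,a_n\rfloor,0)=0\big)\to F_{\rm GUE}(s),\qquad a_n=\Big(\frac{2}{3\pi\phi(0)}\Big)^{2/3}n^{1/3},$$

*where $F_{\rm GUE}$ is the Tracy–Widom distribution function.*

*Moreover, $h$ can be coupled with translated Aztec diamond height functions $h^\pm$ so that, with probability tending to $1$,*

$$h^-\le h\le h^+\quad\text{for}\quad |t|\le n^{2/3}\log n,\quad |x-n\gamma(t/n)|\le n^{1/3}\log n .$$

*Their arctic circles pass within $o(n^{1/3})$ of the origin with the direction of $\gamma$, and have $1+o(1)$ times the curvature of $x=n\gamma(t/n)$.*

The form (2) is the generic behavior at a frozen boundary; see [ADPZ]. For integer dilates of a fixed region with fixed boundary heights, the limit shapes are exact dilates of one another, so (2) is the only hypothesis.

### 1.4. Earlier work and the method

Exact freezing and Tracy–Widom fluctuations are known from explicit formulas for the Aztec diamond [JPS, J1, J2, J3], and for lozenge tilings of hexagons and trapezoids [BKMM, P]. The closest earlier work is that of Huang [H1] and Aggarwal and Huang [AH], who treat lozenge tilings of polygons under a condition on the limit shape. Recently Huang [H2] approximated the inverse Kasteleyn matrix throughout a class of polygons. These arguments use the algebraic structure of polygonal limit shapes [KO]. Theorem 1 assumes nothing about the region or about the regularity of $H$.

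Several of our tools are borrowed.

- Following a particle system along complex characteristics comes from [HL, H1]. The identities in Lemma 5 are related to the dynamical loop equations of [GH].
- Local comparison with solvable tilings is used in [LT, AH, AT].
- The perturbation of curvature in Section 7 follows [AH].
- Doubling of variables is standard for viscosity solutions [CIL].

Section 2 sets up coordinates in which the variational problem is uniform over all slopes. Sections 3 and 4 show that the random height satisfies an approximate maximum principle. Section 5 deduces that only polylogarithmically many level lines can be out of place. There a logarithmic penalty forces the worst discrepancy to occur where $H$ is smooth. Section 6 removes the misplaced lines one at a time and proves Theorem 1. Section 7 proves Theorem 3.

## 2. The variational problem

Throughout, $L=\log n$ and $n$ is large. The letters $C,c$ denote absolute constants, and "small" means less than a suitable absolute constant.

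On the strip $0<\operatorname{Im}k<\pi$, define for $\iota=\pm1$

$$\omega_\iota(k)=\iota\log(1+\iota e^k),\qquad \omega=\omega_++\omega_-,\qquad \beta_\iota(z)=\frac{\operatorname{Im}z}{|1+\iota z|^2}.$$

Each $\omega_\iota$ maps the strip into itself, and $\operatorname{Im}\omega_\iota'(k)=\beta_\iota(e^k)>0$. The map $p(k)=\frac1\pi(\operatorname{Im}k,\operatorname{Im}\omega(k))$ is a diffeomorphism onto $(0,1)^2$.

Up to normalization, $\sigma$ is the continuous convex function on $[0,1]^2$ with $\nabla\sigma(p(k))=(-\operatorname{Re}\omega(k),\operatorname{Re}k)$. It is strictly convex in the interior [CKP, KO]. With $\mathsf s_i=\sin\pi p_i$ and $\mathsf c_i=\cos\pi p_i$, direct computation gives

$$|\omega'|=\mathsf s_2/\mathsf s_1,\qquad \operatorname{Re}\omega'=\mathsf c_1\mathsf c_2\mathsf s_2/\mathsf s_1,\qquad \operatorname{Im}\omega'\ge\mathsf s_2.\tag{3}$$

If $\nabla V=p(k)$, then $\operatorname{div}\nabla\sigma(\nabla V)$ is a positive multiple of

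$$\mathcal LV=\mathsf s_2^2V_{xx}-2\mathsf s_1\mathsf s_2\mathsf c_1\mathsf c_2V_{xt}+\mathsf s_1^2V_{tt}.\tag{4}$$

A *solution* is a $C^2$ function with gradient in $(0,1)^2$ and $\mathcal LV=0$. Equivalently, $k\,dx+\omega(k)\,dt$ is closed.

**Comparison.** Suppose that $\nabla V\in(0,1)^2$ and $\mathcal LV\le0$ near a compact set $E\subset R$, and that $H\le V$ on $\partial E$. Then $H\le V$ on $E$. Otherwise strict convexity and integration by parts show that replacing $H$ by $\min(H,V)$ on $E$ lowers the integral. The same holds with the inequalities reversed. Thus $H$ is a viscosity solution for test functions with gradient in $(0,1)^2$.

On the discrete side, the uniform height function is stochastically increasing in its boundary values [CEP]. The reflection $h\mapsto\lfloor t\rfloor-h(-x,t)$ preserves (1), and acts on slopes by $k\mapsto-\bar k$. The model is also symmetric in $x$ and $t$.

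**Normalized coordinates.** Fix $k_0$, and write $\varrho=\sin\operatorname{Im}k_0$ and $\omega'(k_0)=a+ib$. Set

$$Z=X+iY=\varrho\,(x+\omega'(k_0)t),\qquad q=\frac{k-k_0}{\varrho},\qquad G(q)=\frac{\omega(k)-\omega(k_0)-a(k-k_0)}{\varrho b}.$$

By (3), $|Z|\le|x|+|t|$. We call $k_0$ *moderate* if $p(k_0)\in[n^{-2},1-n^{-2}]^2$. In that case $\varrho,b\ge n^{-2}$.

The function $G'$ maps the unit disc into the upper half-plane, and $G'(0)=i$. Hence **the bounds on $G$ near $0$ do not depend on $k_0$**.

For $w=V-p(k_0)\cdot(x,t)$ we have $\pi(w_X,w_Y)=(\operatorname{Im}q,\operatorname{Im}G(q))$. The equation says that $q\,dX+G(q)\,dY$ is closed. It therefore reads $a_{ij}(\nabla w)w_{ij}=0$, where $a_{ij}(0)=\delta_{ij}$ and the $a_{ij}$ are uniformly smooth near $0$. We call a solution *flat* if $|q|$ is small.

We use Savin's small perturbation theorem [S] in the following form. Let $(a_{ij})$ be positive semidefinite, and $C^2$ and uniformly positive definite near $0$. For each $\varepsilon>0$ there is $c(\varepsilon)>0$, depending otherwise only on these bounds, such that any viscosity solution with $|w|\le c(\varepsilon)$ on the unit disc has $C^2$ norm at most $\varepsilon$ on the disc of radius $\frac12$. To apply it, we cut off $a_{ij}$ away from $0$.

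**Characteristics.** Let $f$ be holomorphic, with $|f'|$ small, near the closed disc with center $Z$ and radius $|Y|/10$. The equations

$$\xi=X+YG'(q),\qquad q=f'(\xi)$$

have a unique solution there, since they define a holomorphic map of the disc into a compact subset. They are the critical point equations of

$$\Psi^f(Z)=f(\xi)+q(X-\xi)+YG(q).$$

Hence $d\Psi^f=q\,dX+G(q)\,dY$, and $V^f=p(k_0)\cdot(x,t)+\frac1\pi\operatorname{Im}\Psi^f$ is a solution. For the same reason,

$$\frac{d}{d\theta}\Psi^{f+\theta g}(Z)=g(\xi_\theta).\tag{5}$$

## 3. An exactly solvable model

**Proposition 4.** *Let $k_0$ be moderate and $1\le s\le n$. Let $f'$ be a polynomial of degree at most $n$ in $(\xi-is)/(\xi+is)$ that is small on the upper half-plane. Then there is a random height function $h'$ on the strip $0\le t\le n^6$ which, given its other values, is uniform on every finite set of interior vertices, and which satisfies*

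$$\mathbb E\exp\Big(2\alpha\max_{|x|\le n^9}|h'-V^f|\Big)\le n^C$$

*for an absolute constant $\alpha>0$.*

We first build the model. Put $\Theta_0(\zeta)=k_0\zeta+f(\varrho\zeta)$ and $\kappa=\operatorname{Re}\Theta_0'(\infty)$. By reflection and an arbitrarily small perturbation, we may assume $\kappa<0$. Then $\operatorname{Re}k_0\le1$.

Let $\rho=\frac1\pi\operatorname{Im}\Theta_0'$ on $[-n^{100},n^{100}]$. Place particles $x_1<\dots<x_N$ at the integers where $\lfloor\int_{-n^{100}}^x\rho\rfloor$ increases.

Let $\Delta$ be the Vandermonde product. A *step of type $\iota$* moves $x$ to $\tilde x$ with probability proportional to $\Delta(\tilde x)e^{\kappa\sum(x_i-\tilde x_i)}$. The allowed moves are $x_i-\tilde x_i\in\{0,1\}$ for $\iota=+$, and $x_{i-1}<\tilde x_i\le x_i$ for $\iota=-$. We take steps of types $\iota_j=(-1)^j$ for $j\ge0$.

Let the $S_i$ be independent with $\mathbb P(S_i=m)\propto e^{\kappa m}$, on $\{0,1\}$ or $\{0,1,2,\dots\}$ respectively. The indicator of an allowed move is $\det[\mathbf 1(x_i-\tilde x_j\in\operatorname{supp}S)]$, and $\mathbb E\Delta(x-S)=\Delta(x)$ by antisymmetry. So for symmetric $\varphi$,

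$$\mathbb E\varphi(\tilde x)=\mathbb E[(\Delta\varphi)(x-S)]/\Delta(x).\tag{6}$$

Up to a common integer constant, let $h'(x,t)$ and $h'(x+\frac12,t+\frac12)$ count the particles at or to the left of $x$ after $2t$ and $2t+1$ steps. The allowed moves are exactly the conditions (1). The probability of a trajectory depends only on its endpoints, which gives the required conditional uniformity.

After $j$ steps, define on the upper half-plane

$$\Phi_j(\zeta)=c_0+\kappa\zeta-\sum_i\log(\zeta-x_i)+\sum_{i<j}\omega_{\iota_i}(\kappa).$$

Here $\operatorname{Im}c_0\in\pi\mathbb Z$, and we normalize $h'$ so that $\operatorname{Im}\Phi_j=\pi h'$ on the real line.

**Lemma 5.** *Let a step of type $\iota$ take $\Phi$ to $\tilde\Phi$. Put $\eta=\operatorname{Im}\zeta$ and $\log z=\iota(\Phi(\zeta+\iota)-\Phi(\zeta))$. Suppose that $|\log z-k_0|\le\varrho/4$ and that $\varrho\eta$ is large. Then $\mathcal M=\tilde\Phi(\zeta)-\Phi(\zeta)-\omega_\iota(\log z)$ satisfies*

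$$\mathbb E|e^{\nu\mathcal M}|\le1+C\beta_\iota(z)/\eta\qquad(\nu=\pm1,\pm i).$$

*Proof.* Let $P(\zeta)=\prod(\zeta-x_i)$, and take one or two points $\zeta_a$. The product $\Delta(x)\Delta(\zeta)\prod P(\zeta_a)$ is a Vandermonde product, so its mean is unchanged when all the variables take an independent step. The quotient $\Delta(x)\Delta(\zeta)/\prod P(\zeta_a)$ is, up to sign, the determinant with columns $1/(\zeta_a-x_i)$ and $1,x_i,x_i^2,\dots$. So a step of the $x_i$ has the same mean effect on it as the opposite step of the $\zeta_a$.

Put $F=e^{\iota\Phi}$, $TF(\zeta)=F(\zeta)+\iota F(\zeta+\iota)$ and $T^*F(\zeta)=F(\zeta)+\iota F(\zeta-\iota)$. Use (6), and invert the geometric series when $\iota=-$. This gives

$$\mathbb E\tilde F=TF,\qquad T^*\,\mathbb E(1/\tilde F)=1/F .$$

The same identities hold for $(\zeta-\zeta')F(\zeta)F(\zeta')$ and $(\zeta-\zeta')/(F(\zeta)F(\zeta'))$ respectively, with the operators acting in both variables.

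Define

$$\tilde z=\frac{\tilde F(\zeta)}{\tilde F(\zeta-\iota)},\qquad M=\frac{\tilde F(\zeta)}{F(\zeta)(1+\iota z)},\qquad M^*=\frac{F(\zeta)(1+\iota\tilde z)}{\tilde F(\zeta)}.$$

With $\zeta'=\bar\zeta$ and $\beta=\beta_\iota(z)$, the four identities become

$$\mathbb EM=\mathbb EM^*=1,\qquad \mathbb E|M|^2=1+\beta/\eta,\qquad \mathbb E\big[|M^*|^2(1-\beta_\iota(\tilde z)/\eta)\big]=1 .$$

The intervals $(\tilde x_i,x_i)$ are disjoint, so $|(\tilde\Phi-\Phi)'|\le\pi/\eta$. Also $|\Phi''|\le C/\eta$. Hence $\log\tilde z=\log z+O(1/\eta)$, and $\beta_\iota(\tilde z)\le C\beta\le C/\varrho$. Furthermore

$$|MM^*-1|^2=\Big|\frac{\tilde z-z}{1+\iota z}\Big|^2\le\frac{C\beta}{\varrho\eta^2}\le \frac{C\beta}{\eta},$$

which is small. It follows that $Q=|M-1|^2+|1/M-1|^2$ has mean at most $C\beta/\eta$.

Both $\tilde\Phi-\Phi$ and $\omega_\iota$ have imaginary part in $[0,\pi]$, so $\iota\mathcal M$ is the principal logarithm of $M$. The elementary inequality $|M^\nu|\le1+\operatorname{Re}\nu(M-1)+CQ$ finishes the proof. ∎

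*Proof of Proposition 4.* **Step 1: the deterministic evolution.** Let $\Theta_j(\zeta)$ be the critical value in $(\xi,k)$ of

$$\Theta_0(\xi)+k(\zeta-\xi)+\sum_{i<j}\omega_{\iota_i}(k).$$

As in Section 2, there is a unique critical point with $\operatorname{Im}\xi>0$. The derivative $\Theta_j'=k$ lies within a small multiple of $\varrho$ of $k_0$, and $\operatorname{Im}\Theta_{2t}(x)=\pi V^f(x,t)$. Put $D_j=\Phi_j-\Theta_j$.

By the Herglotz formula, $\Theta_0'(\zeta)=\kappa+\int\rho(y)\,dy/(y-\zeta)+O(n^{-60})$ for $|\zeta|\le n^{30}$. The particle count differs from $\int\rho$ by $O(1)$. Integrating by parts, we can choose $c_0$ so that $|D_0|\le CL$ for $|\zeta|\le n^{30}$ and $\operatorname{Im}\zeta\ge1$.

**Step 2: a bound on second derivatives.** If $|\Phi_j'(\zeta_*)-k_0|\le\varrho$ and $\operatorname{Im}\zeta_*\ge1/\varrho$, then

$$|\Phi_j''(\zeta)|\le C\varrho\,\frac{\operatorname{Im}\zeta_*}{(\operatorname{Im}\zeta)^2}\qquad\text{for }|\zeta-\zeta_*|\le2\operatorname{Im}\zeta_*.\tag{7}$$

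Suppose first that $\operatorname{Im}k_0\le\pi/2$. Then $\operatorname{Im}\zeta_*\sum|x_i-\zeta_*|^{-2}=\operatorname{Im}\Phi_j'(\zeta_*)\le C\varrho$. Also $|x_i-\zeta_*|\le5|x_i-\zeta|\operatorname{Im}\zeta_*/\operatorname{Im}\zeta$, and (7) follows. If $\operatorname{Im}k_0>\pi/2$, apply the same argument to the vacant sites, using $\sum_{y\in\mathbb Z}(y-\zeta)^{-1}=-\pi\cot\pi\zeta$.

**Step 3: induction along characteristics.** Fix $\lambda\in[CL,n^7]$ and a large constant $C_0$. Put

$$\eta_*=C_0\lambda/\varrho,\qquad \ell=\sqrt{C_0}\,\lambda/\varrho,\qquad \mathcal D_j=\{\operatorname{Im}\zeta\ge\eta_*,\ |\zeta|\le n^{30}-jn^{20}\}.$$

We claim that, except with probability $n^Ce^{-\lambda/4}$,

$$|D_j|\le\lambda\ \text{ on }\mathcal D_j\quad\text{for all }j\le2n^6.\tag{8}$$

The constants $C$ in this step do not depend on $C_0$.

Suppose that the bound holds at time $i$. Let $\zeta\in\mathcal D_i$ be at distance at least $n^{19}$ from the outer arc, and put $\eta=\operatorname{Im}\zeta$. By Cauchy's estimate, (7) applies at $\zeta_*=\operatorname{Re}\zeta+i\max(\eta,2\eta_*)$. So $|\Phi_i''|+|\Theta_i''|\le C\varrho/\eta$ within distance $\eta/2$ of $\zeta$. Combining this with Cauchy's estimate at $\zeta$, or at $\zeta+i\ell$ if $\eta<\eta_*+\ell$, we get

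$$|D_i'(\zeta)|\le\frac{C\lambda}{\eta-\eta_*+\ell}+C\lambda n^{-19}.\tag{9}$$

Fix $\zeta_j\in\mathcal D_j$ and $k=\Theta_j'(\zeta_j)$. Define the deterministic points $\zeta_i=\zeta_{i+1}+\omega_{\iota_i}'(k)$ for $i<j$. Their imaginary parts $\eta_i$ have differences $\beta_i=\beta_{\iota_i}(e^k)$. Each step has length at most $C/\varrho$, so (9) applies at $\zeta_i$.

Abbreviate $\omega_{\iota_i}'(k)$ to $\omega'$. As long as (8) has not failed, Lemma 5 applies at $\zeta_{i+1}$, and

$$\begin{aligned}
\Phi_{i+1}(\zeta_{i+1})-\Phi_i(\zeta_i)&=\mathcal M_i+\omega_{\iota_i}(\log z)-\omega'\,\Phi_i'(\zeta_i)+O(|\omega'|^2\varrho/\eta_i),\\
\Theta_{i+1}(\zeta_{i+1})-\Theta_i(\zeta_i)&=\omega_{\iota_i}(k)-\omega'k,\\
\log z&=k+D_i'(\zeta_i)+O\big((1+|\omega'|)\varrho/\eta_i\big).
\end{aligned}$$

Since $|e^k|\le C$, we have $|\omega'|(1+|\omega'|)\varrho\le C\beta_i$. By the Schwarz–Pick lemma, $|\omega_{\iota_i}''|\le C\beta_i/\varrho$ near $k$. On subtracting, the terms linear in $D_i'$ cancel:

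$$D_{i+1}(\zeta_{i+1})-D_i(\zeta_i)=\mathcal M_i+O\Big(\frac{\beta_i}{\eta_i}+\frac{\beta_i}{\varrho}|D_i'(\zeta_i)|^2\Big).$$

We have $\sum\beta_i/\eta_i\le CL$. By (9), the remaining errors add up to at most $C\lambda^2/(\varrho\ell)+1=C\lambda/\sqrt{C_0}+1$.

If (8) first fails at time $j$, then $|D_j|\ge\lambda-1$ at a point of a fixed net of size $n^C$. For large $C_0$ this forces $|\sum\mathcal M_i|\ge\lambda/2$ along the characteristic through that point. By Lemma 5, the sum stopped at the first failure satisfies $\mathbb E|e^{\nu\sum\mathcal M_i}|\le n^C$. Markov's inequality and a union bound prove the claim.

**Step 4: descent to the real line.** Assume (8), and let $|x|\le n^{11}$. Integrating (7) twice, downward from $x+2i\eta_*$, gives

$$|D_j(x+i\eta)|\le C\lambda\big(1+\log(2\eta_*/\eta)\big)\qquad(0<\eta\le2\eta_*).$$

By Cauchy's theorem on a square of side $\eta_*$, the average of $h'-V^f$ over any real interval of length $\eta_*$ in this range is $O(\lambda)$.

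If $\operatorname{Im}k_0\le\pi/2$, then $h'-V^f+C\varrho x$ is nondecreasing in $x$. Otherwise $h'-V^f-C\varrho x$ is nonincreasing, up to $O(1)$. Averaging on each side of a point gives $|h'-V^f|\le C\lambda$ there. Finally, $|h'-V^f|\le Cn^6$ holds deterministically, so integrating over $\lambda$ proves the proposition. ∎

## 4. A maximum principle for the random height

We return to the uniform height function on $R$, and define

$$u=\alpha^{-1}\log\mathbb E\,e^{\alpha\bar h}.$$

This deterministic function has gradient in $[0,1]^2$ and equals $H$ on $\partial R$.

In this section $k_0$ is moderate, and discs are taken in the coordinate $Z$. Given a flat solution $V$, call a $C^1$ function $g$ *$V$-holomorphic* if $g_Y=G'(q)g_X$. The function $q$ is an example. So is $X-X_0+(Y-Y_0)G'(q)$, for any $X_0,Y_0$.

**Lemma 6.** *Let $V$ be a flat solution on a disc of radius $d\in[L^2,n]$, and let $g$ be $V$-holomorphic there with $|g|\le g_0\le d/L$. For every compact $E\subset R$ in the concentric disc of radius $cd/L$,*

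$$\max_E(u-V-\operatorname{Re}g)\le\max_{\partial E}(u-V-\operatorname{Re}g)+CL+\frac{Cg_0^2}{dL}.$$

*Proof.* Put $m=\lceil10L\rceil$ and $s=d/(20m)$. After a lattice translation, the center is within $2$ of $is$, and $E\subset\{|Z-is|\le s/4\}$.

By Savin's theorem, $d|\nabla q|$ is small on the disc of half the radius. So $\xi=X+YG'(q)$ is a coordinate there, and $V$-holomorphic functions are holomorphic functions of $\xi$ on $|\xi|<d/4$. If $d\Psi=q\,dX+G\,dY$, then $f=\Psi-Y(G-qG')$ satisfies $df=q\,d\xi$. Thus $V=V^f$ for a suitable choice of constant. By (5),

$$V^{f+i\pi g}=V+\operatorname{Re}g+O(sg_0^2/d^2)\quad\text{on }E.$$

As a function of $w=(\xi-is)/(\xi+is)$, the derivative $(f+i\pi g)'$ is holomorphic and small on $|w|\le1-1/m$. Let $\tilde f'$ be its de la Vallée Poussin mean of degree $2m$. This multiplies the maximum on that disc by at most $3$. Passing to $|w|\le1$ multiplies it by at most $(1-1/m)^{-2m}\le16$. So $\tilde f$ satisfies the hypothesis of Proposition 4.

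The two derivatives have the same Taylor coefficients through degree $m$. They therefore differ by $O(2^{-m})$ on $|\xi-is|\le s/2$, where $|w|\le\frac13$. Choose the primitive so that $\tilde f=f+i\pi g$ at $is$. By (5), $\tilde V=V^{\tilde f}$ equals $V^{f+i\pi g}+O(1)$ on $E$.

Take $h'$ from Proposition 4, independent of $h$. Let $E^\circ$ be the set of vertices in $E$ at Euclidean distance more than $3$ from $\partial E$, and let $\partial$ be the set of their outside neighbors. Condition on $h$ and $h'$ off $E^\circ$ and use monotonicity. For $z\in E^\circ$ this gives

$$\mathbb Ee^{\alpha(h-\tilde V)(z)}\le C\,\mathbb Ee^{\alpha\max_\partial(h-\tilde V)}\;\mathbb Ee^{2\alpha\max_E|h'-\tilde V|}\le n^C\max_\partial e^{\alpha(u-\tilde V)} .$$

Since $u$ and $\tilde V$ are Lipschitz, the lemma follows. ∎

**Proposition 7.** *Let $E\subset R$ be compact, let $B\ge0$, and let $L^7+B^2/L^2\le d_0\le n$. If $V$ is a flat solution on the $d_0$-neighborhood $\mathcal U$ of $E$, then*

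$$\max_E\,(u-V-B\operatorname{Re}q^2)\le\max_{\partial E}\,(u-V-B\operatorname{Re}q^2)+CL^5 .$$

*Proof.* For $Z_1\in\partial\mathcal U$ put $\xi_1=X-X_1+(Y-Y_1)G'(q)$. This equals $Z-Z_1$ up to a small relative error. Let $K_1=C_1L^3$ with $C_1$ a large constant, and maximize

$$u-V-B\operatorname{Re}q^2+K_1\log^2(n^2/|\xi_1|)\tag{10}$$

over $E\times\partial\mathcal U$. The last term lies in $[0,4K_1L^2]$. So if the proposition fails, the maximum exceeds all values over $\partial E$ by at least $K_1$.

Let the maximum be attained at $(Z_0,Z_1)$, and put $d=\operatorname{dist}(Z_0,\partial\mathcal U)\ge d_0$. Since $Z_1$ minimizes $|\xi_1(Z_0)|$, we have $d\le|Z_0-Z_1|\le2d$. On $|Z-Z_0|<d/10$, the function $\tau=\log(\xi_1/\xi_1(Z_0))$ is $V$-holomorphic. Because $d|\nabla q|$ is small, $|\tau|$ is comparable to $|Z-Z_0|/d$.

Up to a constant, (10) equals $u-V-\operatorname{Re}g+\frac12K_1|\tau|^2$, where

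$$g=Bq^2+2K_1\log(n^2/|\xi_1(Z_0)|)\,\tau-\tfrac12K_1\tau^2=O(B+K_1L).$$

Let $E'=E\cap\{|Z-Z_0|\le cd/L\}$. Everywhere on $\partial E'$, the function $u-V-\operatorname{Re}g$ is below its value at $Z_0$ by at least $cK_1/L^2=cC_1L$. Lemma 6 bounds this gap by $CL$, with $C$ independent of $C_1$ for large $n$. This is a contradiction. ∎

## 5. Bounding the number of misplaced level lines

**Proposition 8.** *With probability at least $1-n^{-20}$, we have $|\bar h-H|\le K:=3L^{10}$ throughout $R$.*

By Markov's inequality and reflection, it suffices to prove that $u\le H+2L^{10}$. Put $A=L^9$ and

$$\psi(e)=2AL+\max_{0<p<1}\big[A\log(p(1-p))-pe\big].$$

For $|e|\le n$ we have $\psi(e)\ge(-e)_++2A$. The maximizer $p=-\psi'(e)$ satisfies $e=A\big(\frac1p-\frac1{1-p}\big)$. Hence it lies in $[\frac1n,1-\frac1n]$, and $0\le\psi''\le\min(p,1-p)^2/A$.

Let $\mu$ be the supremum of $u(x,t)-H(y,t)-\psi(y-x)$ over horizontal segments from $(x,t)$ to $(y,t)$ in $R$. Since $\psi(0)\le2AL$, we may assume that $\mu>0$ and seek a contradiction.

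At every point of such a segment,

$$u(x,t)-H(y,t)-(x-y)_+\le u-H\le\sqrt2\operatorname{dist}(\cdot,\partial R).\tag{11}$$

So the supremum is attained, say with $y-x=e_0$. Put

$$p=-\psi'(e_0),\qquad\varrho=\sin\pi p,\qquad v(x,t)=H(x+e_0,t)+\psi(e_0)+\mu .$$

Call $(x,y,t)$ *linked* if the segment from $(x,t)$ to $(y+e_0,t)$ lies in $R$ and $\varrho|x-y|\le A$.

The function $1/\min(-\psi',1+\psi')$ is $1/A$-Lipschitz. So $\psi''\le\varrho^2/A$ within distance $A/\varrho$ of $e_0$, and every linked triple satisfies

$$u(x,t)-v(y,t)-p(x-y)\le\frac{\varrho^2(x-y)^2}{2A}.\tag{12}$$

Call a linked triple *deep* if the left side of (12) is at least $-A$. By (11) and the lower bound on $\psi$, its segment is then at distance at least $A/3$ from $\partial R$.

**Lemma 9.** *For each $\varepsilon>0$ there is $c_\varepsilon>0$ such that the following holds for large $n$. Suppose that $(x,x,t)$ is linked and that $u-v\ge-c_\varepsilon A$ at $z=(x,t)$. Then there is a moderate $k_z$ with $\operatorname{Im}k_z=\pi p$ such that $v$ is a solution, with $|k-k_z|\le\varepsilon\varrho$, on the disc of radius $c_\varepsilon A$ about $z$ in the coordinates of $k_z$.*

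*Proof.* Normalize so that $z=0$ and $v(0)=0$. Choose small constants $\theta\ll c_1$, with $c_1$ absolute, and put

$$r_1=\theta A,\qquad y_1=c_1r_1,\qquad\delta=\frac{r_1^2}{100A},\qquad\delta_1=\frac{\delta}{1000}.$$

We take $c_\varepsilon A\le\delta_1$.

For real $s$ let $P_s=px+st$. Let $Z_s=X_s+iY_s$ be the normalized coordinate of the slope $(p,s)$ if $0<s<1$, and let $Z_s=\varrho x$ otherwise. Along the line $\operatorname{Im}k=\pi p$ we have $\pi\,ds=\operatorname{Im}\omega'\,dk$, and the Schwarz–Pick lemma gives $\varrho|\omega''|\le2\operatorname{Im}\omega'$. Together with (3), this yields

$$|Z_s-Z_{s'}|\le2\pi|s-s'||t|\qquad\text{for all real }s,s'.\tag{13}$$

Call $(s,T)$ *$\delta$-good* if for every $|t|\le T$ there is a linked triple with

$$|u-P_s|(x,t)+|v-P_s|(y,t)+\frac{X_s(x,t)^2+X_s(y,t)^2}{A}\le\delta .$$

Such triples are deep. So the $\delta$-good pairs with $T\ge1$ and $Y_s(T)\le y_1$ form a compact set. It contains $(\frac12,1)$. Choose a pair in it with $T$ maximal; necessarily $T\le n$. Steps 1–3 show that $Y_s(T)\ge y_1/2$.

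**Step 1: removing the boundary of $R$.** Consider the rectangle $|X_s|\le r_1$, $|t|\le T$. Let $m_t$ be its center at time $t$, shifted by $e_0/2$.

The segment of any triple in the rectangle passes within $A/10$ of $m_t$. Indeed, it contains $m_t$ if $\varrho|e_0|\ge2r_1$. Otherwise the relation between $e_0$ and $p$ gives $\varrho\ge\frac12$, and the distance is at most $4r_1$. In particular $m_t\in R$. Let $I_t$ be the component of the row of $R$ that contains $m_t$.

Put $u^\flat=\max(u-P_s,-A/2)$ if $x\in I_t$, and $u^\flat=-A/2$ otherwise. Put $v^\flat=\min(v-P_s,A/2)$ if $y+e_0\in I_t$, and $v^\flat=A/2$ otherwise.

A point $x\in I_t$ with $u-P_s\ge-A/2$ forms a deep triple with the $y$ supplied by goodness. So these points form a compact subset of $R$, and $u^\flat$ is continuous on the rectangle. The same holds for $v^\flat$. By (12) and goodness, on each row of the rectangle,

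$$u^\flat(x,t)-v^\flat(y,t)\le\big(X_s(x,t)^2+X_s(y,t)^2\big)/A .$$

Define

$$U(t)=\max_x\,(u^\flat-2X_s^2/A),\qquad W(t)=\min_y\,(v^\flat+2X_s^2/A).$$

Then $-2\delta\le U\le W\le2\delta$. At the two optimizers, the sum of the values of $X_s^2/A$ is at most $W-U$. On the sides $|X_s|=r_1$ we have $u^\flat-2X_s^2/A\le W-r_1^2/A\le-98\delta$, and symmetrically for $v^\flat$.

**Step 2: $U$ is nearly convex and $W$ is nearly concave.** Let $\ell$ be affine with $|\ell|\le6\delta$ on $[-T,T]$. We claim that if $U\le\ell$ at two times, then $U\le\ell+\delta_1$ between them.

Put $s'=s+\ell'$. If $s'\in[\frac1n,1-\frac1n]$, let $V=V^f$ in the coordinates $Z_{s'}$, with $f=2\pi i\xi^2/A$. This solution is flat for $|Z_{s'}|\le10r_1$. By (13), on the rectangle,

$$V+\ell(0)=P_s+\ell+\frac{2X_s^2}{A}+O\Big(\frac{y_1^2}{A}+\frac{r_1^3}{A^2}\Big).$$

The error is $O((c_1^2+\theta)\delta)$. Apply Proposition 7 with $B=0$ to the compact set of Step 1, between the two times. Since $L^5=o(\delta)$, the claim follows.

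For other $s'$, let $s''$ be the nearest number outside $(0,1)$, and take $V=P_{s''}+2(\varrho x)^2/A$. The displayed approximation still holds. Now $u-V$ is monotone in $t$, so its maximum principle is trivial.

The symmetric claim for $W$ follows in the same way from the comparison principle for $H$.

**Step 3: the rectangle is long.** Let $\ell_U\le\ell_W$ be the chords of $U$ and $W$ over $[-T,T]$. Then $U\le\ell_U+\delta_1$ and $W\ge\ell_W-\delta_1$. Since $U(0)\ge-\delta_1$ and $W(0)\le0$, both chords are within $2\delta_1$ of zero at $t=0$. Hence $\ell_W-\ell_U\le8\delta_1$ throughout.

For $t>0$, apply Step 2 to the chord over $[-T,t]$ and evaluate at $0$. This gives $U(t)\ge\ell_U(t)-8\delta_1$. The same holds for $t<0$, and likewise $W\le\ell_W+8\delta_1$.

The optimizers now show, using (13), that $(s',T)$ is $\delta/2$-good for $s'=s+\ell_U'$. So $(s',T')$ is $\delta$-good for $T'$ slightly larger than $T$. By maximality, $Y_{s'}(T)\ge y_1$, and hence $Y_s(T)\ge y_1/2$. Since $Y_s(T)\le n\sin\pi s$ by (3), the slope $(p,s)$ is moderate. It defines $k_z$.

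**Step 4: from a lower bound to flatness.** Divide both $Z_s$ and $v^\flat$ by $y_1/2$, and call the resulting function $w$. On the unit disc it has the following properties.

- We have $w(0)=0$ and $w\ge-\mu_1$, where $\mu_1=6\theta/c_1$.
- It is a viscosity solution where $w<1$.
- It satisfies $w_X\ge-\frac12$ if $p\le\frac12$, and $w_X\le\frac12$ otherwise.

Fix $\varepsilon_1<\frac18$, and suppose that $w>\varepsilon_1$ somewhere in $|Z|\le\frac18$. Then $w\ge\varepsilon_1/2$ on a horizontal segment $S\subset\{|Z|\le\frac14\}$ of length $\varepsilon_1$. Take a smooth probability density $\chi$ compactly supported in $S$, and set

$$\varphi(Z)=\frac{|Z|^2}{4}-\int_S\chi(Z')\log\big(2|Z-Z'|\big)\,|dZ'|.$$

This function is continuous, negative on the unit circle, and at least $\log2$ at $0$. Off $S$ its Laplacian is $1$, and its first two derivatives are bounded in terms of $\varepsilon_1$.

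So for some $\nu=\nu(\varepsilon_1)>0$, the function $\nu\varphi$ is a strict subsolution off $S$ and is everywhere less than $\varepsilon_1/2$. Comparison gives $w(0)\ge\nu\log2-\mu_1$. This is false when $\theta$ is small enough.

Therefore $|w|\le\varepsilon_1$ on $|Z|\le\frac18$. With $\varepsilon_1$ small in terms of $\varepsilon$, Savin's theorem completes the proof. ∎

*Proof of Proposition 8.* Fix a small $\varepsilon$. Let $z_0$ be a point where $\mu$ is attained, so that $u(z_0)=v(z_0)$. Use the coordinates of $k_0=k_{z_0}$, and let $q$ be the normalized slope of $v$.

Let $E$ be the compact set of points that satisfy the hypothesis of Lemma 9 and have $|q|\le4\varepsilon$. On $E$ we have $u\le v$ and $|\operatorname{Im}q|\le\varepsilon$. By the lemma, $v$ is a flat solution on the $\frac12c_\varepsilon A$-neighborhood of $E$.

Take $B=L^{21/4}$ and consider $u-v-B\operatorname{Re}q^2$. At $z_0$ it is at least $-B\varepsilon^2$. At a point of $\partial E$, either $|q|=4\varepsilon$, so that $\operatorname{Re}q^2\ge14\varepsilon^2$, or $u-v=-c_\varepsilon A$. In both cases the function is at most $-14B\varepsilon^2$. This contradicts Proposition 7. ∎

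## 6. The arctic curve theorem

We now use the coordinates $\tau=x-t$ and $y=x+t$, with $y$ vertical. The level curves $\{\bar h=a\}$ with $a\notin\mathbb Z$ are $1$-Lipschitz graphs over $\tau$.

A *bulge* is a closed subset of $R$ enclosed by an arc of such a curve and its chord, which meet only at their endpoints, and on which $|\bar h-a|\le1$. Its width is measured in $\tau$, and its height in $y$ from the chord.

**Lemma 10.** *With probability at least $1-n^{-20}$, every bulge of width $T$ has height at most $C\sqrt{(T+1)L}$.*

*Proof.* The conditions (1) say that the lowest vertices of height $j$ in successive columns form a Schröder path, and that these paths are disjoint. The steps are $(1,\pm1)$ and $(2,0)$, and the nodes are integer vertices. The path with $j=\lceil a\rceil$ stays within $2$ of the curve $\{\bar h=a\}$ in each column.

Consider a high bulge above its chord $\ell$; the other case is symmetric. Let $P,Q$ be the ends of a maximal run of nodes above $\ell+10$ that passes the highest point. Both lie below $\ell+12$. So the following event $\mathcal E_{PQ}$ occurs. A level path runs from $P$ to $Q$ above the line $PQ-2$, and all vertices below it and above $PQ-6$ lie in $R$ and have height $h(P)-1$.

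Let $\mathcal S$ be the distributive lattice of Schröder paths from $P$ to $Q$ above $PQ-2$. On $\mathcal E_{PQ}$, the arc may be replaced by any lower member of $\mathcal S$. Group the configurations in $\mathcal E_{PQ}$ by the result of replacing the arc by the lowest member. Each group is then a down-set in $\mathcal S$. By the FKG inequality, a high arc is no more likely within a group than under the uniform measure on $\mathcal S$.

Take a uniform Schröder path from $P$ to $Q$, and condition on its multiset of steps. Some cyclic shift of the steps stays above the chord, so the path lies in $\mathcal S$ with probability at least $1/T$. By Hoeffding's inequality for sampling without replacement, it rises more than $\lambda$ above the chord with probability at most $Te^{-c\lambda^2/T}$. A union bound over $P$ and $Q$ finishes the proof. ∎

*Proof of Theorem 1.* We work on the events of Proposition 8 and Lemma 10. By symmetry it suffices to treat $p=(0,0)$. We prove the first inequality. The second follows by the same argument after reversing the signs of the coordinates and the heights, which preserves both the equation (4) and the conclusion of Lemma 10.

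Suppose that $H(z)>b>a>\bar h(z+rv_p)$, with $a\notin\mathbb Z$. The vertical segment between the two points has length $2r$ and lies in $\{\bar h<a,\ H>b\}$. This set has compact closure in $R$, because $\bar h=H$ on $\partial R$.

Extend the segment as far as possible within the set. Since both functions are nondecreasing in $x$ and $t$, its ends continue to the left and right as $1$-Lipschitz graphs until they meet. We obtain a lens $\{f(\tau)\le y\le g(\tau)\}\subset R$. On its lower side $H=b$, and on its upper side $\bar h=a$. By Proposition 8, throughout the lens,

$$H<b+K,\qquad \bar h>a-K .$$

We may assume that $|\tau|\le n$ on the lens. We will show that $g-f<2r$, which is a contradiction.

**Step 1: the lower side is nearly concave.** Put $W=K\sqrt n$ and

$$\varphi_0(\tau)=\min_{f\le y\le g}\Big[y-W\Big(\frac{H-b}{K}\Big)^{1/3}\Big],\qquad \varphi=\varphi_0+2W-\frac{W\tau^2}{n^2}.$$

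Then $f-W\le\varphi_0\le f$ and $f\le\varphi\le f+2W$. We claim that $\varphi$ is concave on every interval where $g>f+W$.

If not, there is a parabola with second derivative $2W/n^2$ that touches $\varphi_0$ from below inside a subinterval, and lies strictly below it at the ends. Raise it slightly and call it $\chi$. Put

$$V=b+\vartheta(y-\chi(\tau)),\qquad \vartheta(s)=K(s/W)_+^3 .$$

Consider the part of the lens over the subinterval. We have $H\le V$ on its boundary, and $H>V$ somewhere inside. Add to $\vartheta$ a tiny increasing affine function that is positive on the relevant range, so that $\vartheta'>0$. Then $H-V$ still has a positive interior maximum. At that point $y-\chi\le W$, so

$$\vartheta'\le4K/W,\qquad 0\le\vartheta''\le6K/W^2 .$$

There $V_x=\vartheta'(1-\chi')$ and $V_t=\vartheta'(1+\chi')$ are nonnegative, because $H$ is nondecreasing. If $V_x=0$, then $V_{xx}=-\vartheta'\chi''<0$, and increasing $x$ would increase $H-V$. So $V_x>0$, and likewise $V_t>0$. The viscosity property now gives $\mathcal LV\ge0$.

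On the other hand, substituting into (4) gives

$$\begin{aligned}\mathcal LV={}&\vartheta''\Big[\big(\mathsf s_2(1-\chi')-\mathsf s_1(1+\chi')\big)^2+2(1-\chi'^2)\,\mathsf s_1\mathsf s_2(1-\mathsf c_1\mathsf c_2)\Big]\\&-\vartheta'\chi''\big[\mathsf s_1^2+\mathsf s_2^2+2\mathsf s_1\mathsf s_2\mathsf c_1\mathsf c_2\big]\;\le\;\vartheta'^3\big(C\vartheta'\vartheta''-c\chi''\big).\end{aligned}$$

This is negative, since $\vartheta'\vartheta''\le24K^{-1}n^{-3/2}$ and $\chi''=2Kn^{-3/2}$. The claim is proved.

**Step 2: removing the level lines.** For $0\le j\le\lceil K\rceil$, let $g_j(\tau)$ be the height in the lens at which $\bar h=a-j$, or $f(\tau)$ if there is none. Thus $g_0=g$ and $g_{\lceil K\rceil}=f$. Put

$$e_j=\max\big\{W,\ \max_\tau(g_j-\varphi)\big\}.$$

Suppose that $e_j>e_{j+1}$, with the maximum attained at $\tau_0$. Let $J$ be the component of $\{g_j>\varphi+e_{j+1}\}$ that contains $\tau_0$. On $J$ we have $g>f+W$, so $\varphi+e_{j+1}$ is concave there. Let $\ell$ be a supporting line at $\tau_0$.

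Then $\ell\ge g_{j+1}\ge f$ on $J$, and $g_j\le\ell$ at both ends of $J$. So $g_j$ and $\ell$ enclose a bulge of height at least $e_j-e_{j+1}$. By Lemma 10, $e_j-e_{j+1}\le C\sqrt{nL}$.

Since $e_{\lceil K\rceil}=W$, summing over $j$ gives

$$g-f\le3W+CK\sqrt{nL}<2r .\qquad∎$$

## 7. Back to the Aztec diamond

*Proof of Theorem 3.* Constants may now depend on $F$ and on the bounds in the hypotheses.

**Step 1: the osculating circle.** As a uniform limit of rescaled limit shapes, $F$ satisfies $\mathcal LF=0$ near the origin wherever $F>0$. Expand the trigonometric functions in (4), divide by $\pi^2F_x^3$, and approach the origin. The quadratic terms give minus the second derivative of the level curves, which tends to $-\gamma''(0)$. The quartic terms give $\pi^2v^2(1+v^2)F_xF_{xx}+o(1)$, where $v=-\gamma'(0)$. Hence

$$\gamma''(0)=\tfrac98\pi^2v^2(1+v^2)\,\phi(0)^2 .\tag{14}$$

The limit shape $F^{\rm Az}$ of the Aztec diamond on the unit square is the minimizer there, by [CKP]. By [R, Section 4], inside the circle and for $t<\frac12$,

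$$\pi F^{\rm Az}_x=\arctan\frac{\sqrt{1/4-(x-1/2)^2-(t-1/2)^2}}{1/2-t}.\tag{15}$$

So it has the form (2) along the arc nearest the corner $(0,0)$, and every $v>0$ occurs. Dilate it by a factor $\rho$ and translate it so that its circle osculates $\gamma$ at the origin. By (14), it then has the same value $\phi(0)$.

**Step 2: no line strays far.** Write the curve $x=n\gamma(t/n)$ as $y=\Gamma(\tau)$ for $|\tau|\le cn$. By (14), $\Gamma''\ge c'/n$. Theorem 1 shows that $\bar h=0$ locally below $\Gamma-\varepsilon_nn$, for some $\varepsilon_n\to0$. Hence $h\ge0$ near the curve.

Let $g_j$ be the curve $\bar h=j-\frac12$, and set

$$\varphi=\Gamma-16\varepsilon_nn\,(\tau/cn)^4,\qquad e_j=\max(\varphi-g_j)_+ .$$

By Proposition 8, $e_j=0$ for some $j=O(K)$.

Suppose that $\Delta=e_j-e_{j+1}>0$. The maximum is then attained in $|\tau|\le cn/2$, and $\Delta\le\varepsilon_nn$. Since $\varphi''\ge c'/2n$, the tangent to $\varphi-e_{j+1}$ at that point cuts from $g_j$ a bulge of height at least $\Delta$ and width at most $C\sqrt{\Delta n}$. Lemma 10 gives $\Delta\le Cn^{1/3}L^{2/3}$.

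Put $d=x-n\gamma(t/n)$ and $T=n^{2/3}L^{30}$. Summing over $j$, we find that with probability tending to $1$,

$$h=0\quad\text{locally where }d\le-n^{1/3}L^{11}\text{ and }|t|\le2T.\tag{16}$$

This applies to Aztec diamonds as well.

**Step 3: comparison.** Let $h^\pm$ be Aztec height functions on squares of side $\lfloor(1\pm L^{-40})\rho n\rfloor$. Translate them by lattice vectors so that their circles have the direction of $\gamma$ at $(\mp n^{1/3}/L,0)+O(1)$.

Consider the window $|t|\le T$, $|d|\le n^{1/3}L^{30}$. By Proposition 8, in this window,

$$h=\phi(0)n^{-1/2}d_+^{3/2}+O(K),\qquad h^\pm=\phi(0)n^{-1/2}\big(d\pm b_\pm(t)\big)_+^{3/2}+O(K),$$

where $b_\pm(t)$ is comparable to $n^{1/3}/L+L^{-40}t^2/n$. We check that $h^-\le h\le h^+$ along the boundary of the window.

- On the frozen side, all three functions vanish by (16).
- On the opposite side, the main terms differ by at least $cL^{14}$, which is much larger than $K$.
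- At $|t|=T$, the shift $b_\pm$ is comparable to $n^{1/3}L^{20}$. In each inequality, either the smaller function vanishes by (16), or the main terms differ by at least $cL^{30}$.

Monotonicity in the boundary values now gives the coupling.

**Step 4: the limit law.** Let $\mathsf G(x,t)$ be the last-passage time with independent weights equal to $j\ge1$ with probability $2^{-j}$. For the square of side $m$, [JPS, J2] give

$$\mathbb P\big(h^{\rm Az}(x,t)=0\big)=\mathbb P\big(\mathsf G(x,t)\le m-1\big).$$

By [J1, Theorem 1.2], along any fixed ray $(\mathsf G-g)/\Sigma$ converges in law to $F_{\rm GUE}$, where

$$g=2(x+t)+2\sqrt{2xt},\qquad \Sigma=2^{-1/2}(xt)^{1/6}(g_xg_t)^{2/3}.$$

We can put our observation point on a fixed ray by sliding $h^\pm$ a distance $O(n^{1/3})$ along the tangent. This changes $b_\pm$ by only $O(L^{30})$, so Step 3 is unaffected.

On the arc $g=1$ we have $\frac12-x=g_x\sqrt{xt/2}$, and similarly for $t$. Therefore

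$$(\Sigma/g_x)^3=\frac{(1/2-t)^2}{1-2x}.$$

By (15), this equals $(2/(3\pi\phi))^2$ for $F^{\rm Az}$. After dilation, the horizontal scale of the fluctuations is thus $(1+o(1))a_n$. Both $h^+$ and $h^-$ have the limit stated in the theorem, and hence so does $h$. ∎

## 8. Concluding remarks

### 8.1. Sharpness

Give a large square the boundary height $0$ on its lower and left sides, and $1$ elsewhere. The tiling then consists of a single Schröder bridge. Theorem 1, applied to two independent samples, keeps their bridges within $O(r)$ of each other, whereas they typically separate by order $\sqrt n$. So the exponent $1/2$ cannot be lowered.

We have not found the optimal power of the logarithm. We expect that $r=C\sqrt{n\log n}$ suffices.

### 8.2. Other weights

The proof is tied to the domino weights through the explicit surface tension and Lemma 5. For uniformly random alternating sign matrices, the other problem raised in [R], the arctic curve, the limit shape and the edge fluctuations are now known [A, BO, Li]. It would be interesting to have Theorem 1 for that model in arbitrary regions.
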